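\documentclass{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\dirE}{\vec{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\outdeg}{outdeg}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\tr}{tr}

\title{Improving the Moore bound by a polynomial term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Moore bound $M$ is the classical lower bound on the order of a graph of given degree and girth.
Apart from recent results of Garbe for girths $7$ and $11$, it has been improved only by additive constants.
We add to it a fixed power of $M$.
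There are absolute constants $c>0$ and $g_0$ such that, for every degree $d\ge3$ and every girth divisible by $g_0$,
at least $M+M^c$ vertices are needed.
For every large girth, and degree large in terms of the girth, the exponent can be taken arbitrarily close to $1/3$.
Both results hold for irregular graphs, with $M$ the bound of Alon, Hoory and Linial.
The second has an analogue, with exponent $1/6$, for the degree/diameter problem.
\end{abstract}

\section{Introduction}

\subsection{The Main Players}

Let $G$ be a finite simple graph with $n$ vertices, minimal degree at least two, average degree $\bar d$ and girth at least $g$.
Write $\dirE$ for its set of directed edges, and put $m=\lceil g/2\rceil$ and $k=m-1$.
We are concerned with three quantities:
\begin{itemize}
\item The average growth rate $\Lambda=\prod_v(\deg(v)-1)^{\deg(v)/|\dirE|}$. It satisfies $\Lambda\ge\bar d-1$ by convexity.
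\item The Moore bound
\[
M=\begin{cases}
1+\bar d\,(1+\Lambda+\dots+\Lambda^{k-1}) & \text{if } g=2k+1,\\
2\,(1+\Lambda+\dots+\Lambda^{k}) & \text{if } g=2k+2.
\end{cases}
\]
For a $d$-regular graph this is the classical Moore bound $M(d,g)$, and in general $M\ge M(\bar d,g)$.
\item The excess $\Delta=n-M$.
\end{itemize}
The counting argument of Alon, Hoory and Linial~\cite{AHL}, recalled in Subsection~\ref{sub:excess}, gives $\Delta\ge0$.
Our aim is to bound $\Delta$ from below by a power of $M$.

\subsection{Some Motivation}

Eisner and Hoory~\cite{EH} characterized the graphs whose universal covering tree has growth rate $\rho$ equal to $\Lambda$.
When $\rho>\Lambda$, the lifts of the graph exceed the bound $M$ by a factor exponential in the girth~\cite{Hoory}.
This leaves the case $\rho=\Lambda$, and above all the regular graphs, where counting vertices in a ball gives nothing more.

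For regular graphs the Moore bound reads $g\le 2\log_{d-1}n+O(1)$.
For suitable degrees, the graphs of Lubotzky et al.~\cite{LPS} achieve the constant $4/3$ in place of $2$,
and a recent construction achieves $8/5$, see~\cite[Lemma 5]{KR}.
The bound itself has hardly moved.
For $d\ge3$, equality is impossible unless $g\in\{3,4,5,6,8,12\}$~\cite{FH,Singleton,BI73,Damerell}.
Bannai and Ito~\cite{BI81} and Biggs and Ito~\cite{BiggsIto} excluded the next one or two values of the excess.
Bollob\'as~\cite{Bollobas} asked in 1978 whether the least possible excess is bounded by an absolute constant.
This was answered only recently by Garbe~\cite{Garbe}, who proved the lower bounds $(1-o(1))d/8$ for girth $7$ and $\Omega(d^{3/5})$ for girth $11$.

A second motivation is the degree/diameter problem.
A graph of maximal degree $d$ and diameter $k$ has at most $M(d,2k+1)$ vertices, and the difference is called its defect.
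Cames van Batenburg and Korsky~\cite{CK} showed that for fixed $k$ the defect can be $o(d^k)$.
In the other direction, Garbe~\cite{Garbe} answered a question of Bermond and Bollob\'as~\cite{BB}
by proving that it is $\Omega(d^{1/2})$ for $k=3$ and $\Omega(d^{3/10})$ for $k=5$.

\subsection{Our Results}

Our main result holds for all degrees, including cubic graphs.
There are absolute constants $c>0$ and $g_0$ such that
\begin{equation}\label{eq:intro1}
n\ge M+M^{c}\qquad\text{whenever $\Lambda\ge2$ and $g_0$ divides $g$.}
\end{equation}
In particular, this applies to all graphs of minimal degree at least two and average degree at least three.

The second result removes the divisibility condition when the degree is large.
For every $g\ge13$ other than $15,19,23,47$, we give an explicit exponent $\gamma(g)\ge g/7-1$ for which
\begin{equation}\label{eq:intro2}
n\ge M+\Lambda^{\gamma(g)-o(1)}\qquad\text{as }\Lambda\to\infty.
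\end{equation}
The ratio $\gamma(g)/k$ tends to $1/3$, so for large $g$ the excess is at least nearly $M^{1/3}$.
The third result is that, for the corresponding diameters $k$, the defect is at least $d^{\gamma(2k+1)/2-o(1)}$.

These bounds do not change the leading term $M$, and so they do not lower the constant $2$ above.
The constant $g_0$ given by our proof is very large, and the error term in~\eqref{eq:intro2} is ineffective.

The proofs begin as in~\cite{Garbe}: a small excess confines the eigenvalues to $k$ short intervals,
and one looks for a non-zero integer that is then forced to have absolute value less than one.
Garbe uses the determinant of a specially chosen polynomial in the adjacency matrix.
We use products of differences of eigenvalues, in the manner of Schur~\cite{Schur} and Serre~\cite{Serre}.
These show that algebraic integers of small multiplicity must be spread almost evenly among the intervals, whereas the spectrum of the graph is not.
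The difficulty is with eigenvalues of large multiplicity.
For~\eqref{eq:intro1} we handle them by comparing the spectrum with copies of itself rotated by roots of unity.
For~\eqref{eq:intro2} we use Diophantine approximation.

Section~\ref{sect:prelim} collects the tools.
Section~\ref{sect:small} shows that a graph of small excess is almost regular and has a clustered spectrum.
Section~\ref{sect:main} proves~\eqref{eq:intro1}, and Section~\ref{sect:large} proves~\eqref{eq:intro2} and the bound on the defect.
The last section lists open questions.

\section{Preliminaries}\label{sect:prelim}

Throughout, $g\ge7$, logarithms are natural, $\varphi$ is Euler's function and $J$ is the all-ones matrix.
The eigenvalues of a graph are those of its adjacency matrix, and $\mult(\lambda)$ is the multiplicity of $\lambda$.

\subsection{Non-Backtracking Walks and their Polynomials}

Given a graph with adjacency matrix $A$ and diagonal degree matrix $D$,
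let $A_j(u,v)$ be the number of non-backtracking walks with $j$ edges from $u$ to $v$.
Then $A_0=I$, $A_1=A$, $A_2=A^2-D$, and $A_{j+1}=AA_j-(D-I)A_{j-1}$ for $j\ge2$.

For an integer $q\ge2$ and $d=q+1$, define polynomials by $P_0=1$, $P_1=x$, $P_2=x^2-d$, and $P_{j+1}=xP_j-qP_{j-1}$ for $j\ge2$.
The sums $U_j=P_j+P_{j-2}+\cdots$ satisfy $U_{j+1}=xU_j-qU_{j-1}$ for $j\ge1$, and therefore
\begin{equation}\label{eq:cheb}
U_j(2\sqrt q\cos\theta)=q^{j/2}\,\frac{\sin (j+1)\theta}{\sin\theta}.
\end{equation}
Also, $|U_j(x)|\ge q^{j/2}$ for real $x$ with $|x|\ge2\sqrt q$. We put
\[
F=\begin{cases}U_k+U_{k-1}=P_0+P_1+\dots+P_k&\text{if $g$ is odd,}\\ U_k&\text{if $g$ is even.}\end{cases}
\]
In a $d$-regular graph $A_j=P_j(A)$. In an almost regular graph this remains true on a large subspace.

\begin{lemma}\label{lem:W}
In any graph, let $S$ be the set of vertices of degree different from $d$,
and let $A'$ be the adjacency matrix after deleting the edges that meet $S$.
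There is a subspace $W$ of codimension at most $m|S|$ such that, for $f\in W$ and $0\le j\le k$,
the vector $A_jf$ vanishes on $S$ and equals both $P_j(A)f$ and $P_j(A')f$.
\end{lemma}

\begin{proof}
Let $W$ consist of those $f$ for which $f_j=A_jf$ vanishes on $S$ for all $0\le j\le k$.
Then $Df_j=df_j$, so the vectors $f_j$ satisfy the recurrence defining $P_j(A)f$.
This recurrence shows that $Af_j$ also vanishes on $S$ for $j<k$. Hence $Af_j=A'f_j$, and $f_j=P_j(A')f$ as well.
\end{proof}

We count eigenvalues by means of the Frobenius norm.
If $\|Nf\|^2\ge\beta\|f\|^2$ for all $f$ in a subspace $Y$, then summing over an orthonormal basis of $Y$ gives
\begin{equation}\label{eq:frob}
\dim Y\le\|N\|_{\mathrm F}^2/\beta.
\end{equation}

\subsection{The Excess and the Non-Backtracking Random Walk}\label{sub:excess}

Let $e_0,e_1,\dots$ be the non-backtracking random walk on $G$, started at a uniform directed edge.
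Every $e_i$ is uniform, and $\outdeg(e)$ denotes the degree of the head of $e$ minus one. Let
\[
X_\ell=\sum_{i=0}^{\ell-1}\log\frac{\outdeg(e_i)}{\Lambda}.
\]
Up to centering and scaling, this is the number of random bits used by the walk, whose fluctuations are studied in~\cite{EH}.
It has mean zero.
A given non-backtracking walk $(e_0,\dots,e_\ell)$ has probability $(|\dirE|\Lambda^\ell e^{X_\ell})^{-1}$.
So the number of such walks is
\begin{equation}\label{eq:walks}
|\dirE|\,\Lambda^\ell\,\bigl(1+\E[\chi(X_\ell)]\bigr),\qquad\text{where }\chi(x)=e^x-1-x\ge\tfrac13\min(x^2,1).
\end{equation}

If $g$ is odd, let $N=J-(A_0+\dots+A_k)$.
If $g$ is even, let $A_*=A_k+A_{k-2}+\cdots$, and let $N$ be the $\dirE\times V(G)$ matrix
\[
N\bigl((u,v),y\bigr)=1-A_*(u,y)-A_*(v,y).
\]

\begin{lemma}\label{lem:N}
The entries of $N$ are $0$ or $1$, and
\[
\|N\|_{\mathrm F}^2=\begin{cases}
n\Delta-|\dirE|\sum_{\ell=0}^{k-1}\Lambda^\ell\,\E[\chi(X_\ell)]&\text{if $g$ is odd,}\\[3pt]
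|\dirE|\Delta-2|\dirE|\sum_{\ell=0}^{k}\Lambda^\ell\,\E[\chi(X_\ell)]&\text{if $g$ is even.}
\end{cases}
\]
In particular $\Delta\ge0$.
\end{lemma}

\begin{proof}
The covering map from the universal covering tree is injective on sets of diameter less than $g$.
For odd $g$, the sum $\sum_{j\le k}A_j(u,y)$ counts the lifts of $y$ in a ball of radius $k$, so it is at most one.
For even $g$, fix a lift of the edge $uv$.
A lift of $y$ at distances $j$ and $j+1$ from its two ends contributes one to $A_*(u,y)+A_*(v,y)$ if $j\le k$, and zero otherwise.
The vertices with $j\le k$ form a set of diameter $2k+1$, so this sum is also at most one.

Thus $\|N\|_{\mathrm F}^2$ is the sum of the entries of $N$.
Writing $\omega_\ell$ for the number in~\eqref{eq:walks}, this sum is $n^2-n-\sum_{\ell<k}\omega_\ell$ for odd $g$,
and $|\dirE|n-2\sum_{\ell\le k}\omega_\ell$ for even $g$.
\end{proof}

\subsection{Tools from Number Theory}

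The eigenvalues of a graph are algebraic integers, and conjugate eigenvalues have the same multiplicity.
A non-zero algebraic integer fixed by all Galois automorphisms has absolute value at least one.
The main theorem rests on these two facts. In Section~\ref{sect:large} we also use three classical theorems.

\begin{theorem}[see Chapters 6 and 7 of~\cite{BG}]\label{thm:tools}\leavevmode
\begin{enumerate}
\item (Roth) If $a$ is a real algebraic irrational and $\delta>0$, then $|a-t/q|\le q^{-2-\delta}$ has finitely many solutions in integers $t$ and $q\ge1$.
\item (Schmidt) Let $L_1,\dots,L_r$ be linearly independent linear forms in $r$ variables with algebraic coefficients, and let $\delta>0$.
The non-zero $x\in\Z^r$ with $\prod_l|L_l(x)|\le\|x\|^{-\delta}$ lie in finitely many proper subspaces of $\Q^r$.
\item (Siegel) If an absolutely irreducible affine curve over $\Q$ has infinitely many integer points,
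then its smooth projective model has at most two points at infinity.
\end{enumerate}
\end{theorem}

\section{Graphs of Small Excess}\label{sect:small}

Assume that $\Lambda\ge2$. Let $q$ be an integer nearest to $\Lambda$, and put
\[
d=q+1,\qquad \sigma=\Delta\,\Lambda^{3-k}.
\]
Let $S$ be the set of vertices of $G$ of degree different from $d$.
Deleting the edges that meet $S$ leaves a spanning subgraph $G'$ of maximal degree at most $d$, with adjacency matrix $A'$.
We first show that little is deleted when $\sigma$ is small.

\begin{lemma}\label{lem:regular}
We have $|S|\le162\,\sigma n$ and $\sum_v(d-\deg_{G'}(v))\le216\,\sigma nd$.
\end{lemma}

\begin{proof}
Let $\ell=k-1$ for odd $g$, and $\ell=k$ for even $g$.
Since $\|N\|_{\mathrm F}^2\ge0$ and $\bar d\le2\Lambda$, Lemma~\ref{lem:N} gives
\[
|\dirE|\,\E[\chi(X_\ell)+\chi(X_{\ell-1})]\le n\Delta\Lambda^{2-k}=\sigma n/\Lambda.
\]
The difference $X_\ell-X_{\ell-1}$ equals $y(v)=\log((\deg(v)-1)/\Lambda)$, where $v$ is the head of a uniform directed edge.
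Using~\eqref{eq:walks} and $\min((a-b)^2,1)\le2\min(a^2,1)+2\min(b^2,1)$, we obtain
\begin{equation}\label{eq:stab}
\sum_v\deg(v)\min(y(v)^2,1)\le6\sigma n/\Lambda.
\end{equation}
For $v\in S$ we have $|\deg(v)-1-\Lambda|\ge1/2$, so $|y(v)|\ge1/(3\Lambda)$.
Hence $\sum_{v\in S}\deg(v)\le54\sigma n\Lambda$.
Moreover, either $|y(v)|\ge1$ or $\deg(v)\ge\Lambda/3$, so each $v\in S$ contributes at least $1/(27\Lambda)$ to~\eqref{eq:stab}.
This bounds $|S|$. Finally, $\sum_v(d-\deg_{G'}(v))\le d|S|+\sum_{v\in S}\deg(v)$.
\end{proof}

The next lemma locates the spectrum. For regular graphs of odd girth it is the mean square estimate used in~\cite{Garbe}.

\begin{lemma}\label{lem:cluster}
For every $\beta>0$, the fraction of eigenvalues $\lambda$ of $G'$ with $F(\lambda)^2>\beta$, counted with multiplicity, is at most
\[
\frac1n+162\,m\sigma+\frac{36\Delta}{\beta}+\left(\frac{4\sqrt q}{(\sqrt q+1)^2}\right)^{2k}.
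\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:W} to $G$, and let $W_0$ consist of the vectors in $W$ whose entries sum to zero.
Its codimension is at most $1+162\,m\sigma n$.

If $g$ is odd, then $Nf=-F(A')f$ on $W_0$, and $\|N\|_{\mathrm F}^2\le n\Delta$.
Apply~\eqref{eq:frob} to the intersection of $W_0$ with the span of the eigenvectors in question.

If $g$ is even and $f\in W_0$, then $h=A_*f=F(A')f$ vanishes on $S$, and
\[
\|Nf\|^2=\sum_{(u,v)\in\dirE}(h(u)+h(v))^2=2f^T(dI+A')F(A')^2f.
\]
For $\lambda\ge-(\sqrt q+1)^2/2$ we have $d+\lambda\ge(\sqrt q-1)^2/2\ge d/36$.
As $\|N\|_{\mathrm F}^2\le 2dn\Delta$, the same argument bounds the contribution of these eigenvalues by the first three terms.
The other eigenvalues are covered by the last term, because $\tr (A')^{2k}\le n(2\sqrt q)^{2k}$.
Indeed, closed walks of length $2k<g$ in $G'$ lift to closed walks in a subtree of the $d$-regular tree, whose adjacency operator has norm $2\sqrt q$.
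\end{proof}

We also need the usual Christoffel function bound on multiplicities.

\begin{lemma}\label{lem:mult}
Every eigenvalue $\lambda\in[-2\sqrt q,2\sqrt q]$ of $G'$ satisfies $\mult(\lambda)/n\le18/m+216\,m\sigma d$.
\end{lemma}

\begin{proof}
Let $n_0=1$ and $n_j=dq^{j-1}$ for $j\ge1$. Put $p_j=P_j(\lambda)/\sqrt{n_j}$ and $K=\sum_{j=0}^kp_j^2$.
The walk matrices $A'_0,\dots,A'_k$ of $G'$ are $0$-$1$ matrices with disjoint supports, and $A'_j$ has at most $n_j$ ones in a row.
So $\sum_j p_jA'_j/\sqrt{n_j}$ has squared Frobenius norm at most $nK$.
By Lemma~\ref{lem:W}, now applied to $G'$, this matrix acts as the scalar $K$ on a subspace of the $\lambda$-eigenspace
of codimension at most $216\,m\sigma nd$. By~\eqref{eq:frob}, that subspace has dimension at most $n/K$.

The recurrence gives $P_j^2-P_{j-1}P_{j+1}=q^{j-2}(d^2-x^2)$ for $j\ge2$. Therefore
\[
p_{j-1}^2+p_j^2+p_{j+1}^2\ge p_j^2-p_{j-1}p_{j+1}=\frac{d^2-\lambda^2}{dq}\ge\frac{(q-1)^2}{q(q+1)}\ge\frac16,
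\]
and $K\ge1+\lfloor k/3\rfloor/6\ge m/18$.
\end{proof}

\section{The Main Theorem}\label{sect:main}

\begin{theorem}\label{thm:main}
There are an absolute constant $c>0$ and a positive integer $g_0$ with the following property.
If $g$ is a multiple of $g_0$, then every graph of minimal degree at least two and girth at least $g$, with $\Lambda\ge2$, has at least $M+M^c$ vertices.
\end{theorem}

The proof is by contradiction and has three steps.
In Subsection~\ref{sub:circle} we move the spectrum to a circle, where it concentrates near the $g$-th roots of unity and has a non-zero second Fourier coefficient.
In Subsection~\ref{sub:crowded} we discard the points that coincide with many rotations of other points, and show that the Fourier coefficient survives.
In Subsection~\ref{sub:rotate} we compare what is left with its rotations.

\subsection{The spectrum on a circle}\label{sub:circle}

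Let $B$ be the number of roots of unity of degree at most $200$ over $\Q$, and let $L=2000B$.
Since the sum of the reciprocals of the primes diverges, we can fix an odd integer $R$ with
\begin{equation}\label{eq:R}
R/\varphi(R)>512L.
\end{equation}
It suffices to prove the bound, with some $c>0$, for all sufficiently large multiples $g$ of $2R$.
If this fails, there is a sequence of graphs with $\Lambda\ge2$ and
\[
g=2m\to\infty,\qquad R\mid m,\qquad \Delta\le M^{o(1)}.
\]
For the rest of this section we fix such a sequence, take its members to be sufficiently far along, and use the notation of Section~\ref{sect:small}.
The integer $q\ge2$ may vary arbitrarily along the sequence. Eigenvalues are those of $G'$.

Since $\sqrt q\le\Lambda\le q^2$, we have $\Delta\le q^{o(m)}$ and $m^2\sigma d\to0$.
Put $\beta=m^2(\Delta+1)=q^{o(m)}$. Call an eigenvalue \emph{good} if $F(\lambda)^2\le\beta$, and \emph{bad} otherwise.
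We have $n\ge2^k$ and $4\sqrt q/(\sqrt q+1)^2<0.98$.
So by Lemma~\ref{lem:cluster}, the fraction of bad eigenvalues is $o(1/m)$.

For a non-zero complex number $\alpha$ let
\[
\lambda(\alpha)=\alpha+q/\alpha,\qquad \mu(\alpha)=\frac{\mult(\lambda(\alpha))}{2n}.
\]
Then $\mu$ is a finitely supported measure of mass at most one.
It is invariant under $\alpha\mapsto q/\alpha$ and under Galois automorphisms.
For $\alpha$ in its support, $\alpha$ and $q/\alpha$ are algebraic integers, and $|\alpha|+|q/\alpha|\le d$ because $\lambda(\alpha)\in[-d,d]$.
We call $\alpha$ good or bad according to $\lambda(\alpha)$.
The bad points have total mass $o(1/m)$.
Let $\T_r$ denote the group of $r$-th roots of unity, and let
\[
\varepsilon=\sqrt\beta\,q^{-k/2}=q^{-(1/2-o(1))m}.
\]

\begin{lemma}\label{lem:circle}
For every good $\alpha$, the point $\alpha/\sqrt q$ lies on the unit circle, within $\varepsilon$ of $\T_g$.
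Furthermore, $\mu(\alpha)\le10/m$ for all $\alpha$, and
\[
\sum_{\alpha\text{ good}}\mu(\alpha)\,\alpha^2/q\le-\tfrac14+o(1).
\]
\end{lemma}

\begin{proof}
As $\beta<q^k$, a good eigenvalue has the form $2\sqrt q\cos\theta$ with $0<\theta<\pi$.
The corresponding points are $\sqrt q\,e^{\pm i\theta}$.
By~\eqref{eq:cheb} we have $|\sin m\theta|\le\varepsilon$, so $\theta$ is within $\varepsilon$ of a multiple of $\pi/m$.
The bound on $\mu(\alpha)$ follows from Lemma~\ref{lem:mult} for good points, and from the total mass of the bad points otherwise.
Finally, $\cos2\theta=\lambda^2/(2q)-1$ and $\tr (A')^2\le nd$.
So the displayed sum is real and at most $d/(2q)-1+o(1)$, where $d/(2q)\le3/4$.
\end{proof}

\subsection{Discarding the crowded cosets}\label{sub:crowded}

Call a coset $O=\alpha\T_R$ \emph{crowded} if $\mu(O)>L/m$.
Let $\nu$ be the restriction of $\mu$ to the points outside the crowded cosets.
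Like $\mu$, it is invariant under $\alpha\mapsto q/\alpha$ and under Galois automorphisms.
For $\omega\in\T_g$, let $p(\omega)$ be the $\nu$-mass of the good points $\alpha$ with $|\alpha/\sqrt q-\omega|\le\varepsilon$.
Each good point is counted exactly once. Put $\hat p(j)=\sum_\omega p(\omega)\omega^j$.

\begin{lemma}\label{lem:bias}
$|\hat p(2)|\ge1/8$.
\end{lemma}

\begin{proof}
A crowded coset contains a point of mass more than $L/(Rm)$. That point is good, so the whole coset lies on the circle $|\alpha|=\sqrt q$.
For a crowded coset $O$ let $Z(O)=\bigl|\sum_{\alpha\in O}\mu(\alpha)\alpha^2/q\bigr|$.

Let $\tau$ be a uniformly random automorphism of a finite Galois extension of $\Q$ containing $\T_R$ and the support of $\mu$.
It permutes the crowded cosets, and
\[
Z(\tau O)^2=\sum_{\alpha,\alpha'\in O}\mu(\alpha)\mu(\alpha')\,\tau\bigl((\alpha/\alpha')^2\bigr).
\]
The conjugates of a root of unity of degree $s$ sum to $0$ or $\pm1$, so their mean has absolute value at most $1/s$.
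Since $R$ is odd, for fixed $\alpha$ the roots of unity $(\alpha/\alpha')^2$ are distinct, and at most $B$ of them have degree at most $200$. Hence
\[
\E_\tau[Z(\tau O)^2]\le\mu(O)\left(\frac{10B}{m}+\frac{\mu(O)}{200}\right)\le\frac{\mu(O)^2}{100}.
\]
Summing over the crowded cosets, $\sum_OZ(O)=\sum_O\E_\tau[Z(\tau O)]\le1/10$.
The bad points in these cosets contribute $o(1)$.
Therefore Lemma~\ref{lem:circle} gives $|\hat p(2)|\ge1/4-1/10-o(1)$.
\end{proof}

\subsection{Comparing the spectrum with its rotations}\label{sub:rotate}

For $\zeta\in\T_R\subset\T_g$, we measure the near and the exact coincidences between $\nu$ and its rotation by
\[
C(\zeta)=g\sum_{\omega\in\T_g}p(\omega)p(\zeta\omega)=\sum_{j=0}^{g-1}|\hat p(j)|^2\zeta^j,
\qquad
C_0(\zeta)=g\sum_\alpha\nu(\alpha)\nu(\zeta\alpha).
\]
Since $\nu(\alpha\T_R)\le L/m$ for every $\alpha$,
\begin{equation}\label{eq:exact}
\sum_{\zeta\in\T_R}C_0(\zeta)\le2L.
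\end{equation}
For a function $\Phi$ on $\T_R$, let $\langle\Phi\rangle(\zeta)$ be its average over the elements of the same order as $\zeta$.

\begin{lemma}\label{lem:energy}
There is a real function on $\T_R$, given by a convergent sum $\Phi(\zeta)=\sum_{j\in\Z}a_j\zeta^j$ with all $a_j\ge0$ and $a_2\ge1/64-o(1)$, such that
\[
\langle\Phi\rangle(\zeta)\le2\langle C_0\rangle(\zeta)+o(1)\qquad\text{for all }\zeta\in\T_R.
\]
\end{lemma}

\begin{proof}
Let
\[
\mathcal E(\zeta)=\sum_{\lambda(\alpha')\ne\lambda(\zeta\alpha)}\nu(\alpha)\nu(\alpha')\log|\lambda(\alpha')-\lambda(\zeta\alpha)|.
\]
The differences here are non-zero algebraic integers, and the weights $2n\nu(\alpha)$ are Galois invariant non-negative integers.
So the sum of $4n^2\mathcal E(\zeta)$, over all $\zeta$ of a given order, is the logarithm of a positive integer. That is,
\begin{equation}\label{eq:integer}
\langle\mathcal E\rangle\ge0.
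\end{equation}

We now bound $\mathcal E(\zeta)$ from above.
All the differences have absolute value at most $2d$, so the pairs containing a bad point contribute at most $o(\log q)$.
For good points $\alpha=\sqrt q\,y$ and $\alpha'=\sqrt q\,y'$ we have
\[
|\lambda(\alpha')-\lambda(\zeta\alpha)|=\sqrt q\,|1-u_1|\,|1-u_2|,\qquad u_1=\zeta y/y',\quad u_2=\zeta yy'.
\]
Let $r=1-1/m$, and for $|u|=1$ let
\[
K(u)=-\log|1-ru|=\sum_{j\ne0}\frac{r^{|j|}}{2|j|}\,u^j .
\]
Then $|K(u)|\le\log m$.
The identity $|1-ru|^2=(1-r)^2+r|1-u|^2$ gives
\[
\log|1-u|\le-K(u)+O(1/m).
\]
If $|1-u|\le2\varepsilon$, we have the stronger bound
\[
\log|1-u|\le-K(u)-T,\qquad\text{where }T=\log\frac1{2\varepsilon m}>0.
\]

The good pairs with $|1-u_1|\le2\varepsilon$ have mass at least $C(\zeta)/g$.
The symmetry $\alpha'\mapsto q/\alpha'$ exchanges $u_1$ and $u_2$, so the same holds for $u_2$.
The pairs omitted from $\mathcal E(\zeta)$ are those with $\alpha'\in\{\zeta\alpha,q/(\zeta\alpha)\}$.
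They have mass at most $2C_0(\zeta)/g\le20/m$, so including them changes the sums of $K(u_1)$ and $K(u_2)$ by $o(1)$. Altogether,
\begin{equation}\label{eq:upper}
\mathcal E(\zeta)\le\frac{\hat p(0)^2}{2}\log q-2Q(\zeta)-\frac{2T}{g}\bigl(C(\zeta)-2C_0(\zeta)\bigr)+o(\log q),
\end{equation}
where
\[
Q(\zeta)=\sum_{\alpha,\alpha'\text{ good}}\nu(\alpha)\nu(\alpha')K(\zeta y/y')
=\sum_{j\ne0}\frac{r^{|j|}}{2|j|}\Bigl|\sum_{\alpha\text{ good}}\nu(\alpha)y^j\Bigr|^2\zeta^j .
\]
Let $h=4T/(g\log q)$. By the value of $\varepsilon$, we have $h\le1$ and $h\to1$. Put
\[
\Phi(\zeta)=h\bigl(C(\zeta)-\hat p(0)^2\bigr)+\frac{4Q(\zeta)}{\log q}.
\]
Its coefficients are non-negative, and $a_2\ge h/64$ by Lemma~\ref{lem:bias}.
Dividing~\eqref{eq:upper} by $\frac12\log q$ and using~\eqref{eq:integer}, we get
$\langle\Phi\rangle\le2h\langle C_0\rangle+(1-h)\hat p(0)^2+o(1)$, which proves the lemma.
\end{proof}

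\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Phi$ be given by Lemma~\ref{lem:energy}.
By~\eqref{eq:exact}, the positive values of $\langle\Phi\rangle$ on $\T_R$ sum to at most $4L+o(1)$.
The sum of all its values is $R\sum_{R\mid j}a_j\ge0$. Hence
\[
\sum_{\zeta\in\T_R}|\langle\Phi\rangle(\zeta)|\le8L+o(1).
\]
The Ramanujan sum $c_R(\zeta)=\sum_{j\in(\Z/R)^\times}\zeta^{-j}$ depends only on the order of $\zeta$, and $|c_R(\zeta)|\le\varphi(R)$.
Since $2$ is coprime to $R$,
\[
Ra_2\le R\sum_{\gcd(j,R)=1}a_j=\sum_{\zeta\in\T_R}\langle\Phi\rangle(\zeta)\,c_R(\zeta)\le\varphi(R)\,(8L+o(1)).
\]
In the limit $R/\varphi(R)\le512L$, contradicting~\eqref{eq:R}.
\end{proof}

\section{Graphs of Large Degree}\label{sect:large}

\subsection{An Explicit Exponent for Fixed Girth}

Call $g$ \emph{admissible} if $g\ge13$ and $g\notin\{15,19,23,47\}$.
Let $H$ be the group $(\Z/m)^\times$ if $g$ is even, and its subgroup $\{\pm j^2: j\in(\Z/m)^\times\}$ if $g$ is odd. Put
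\[
\psi=|H|,\qquad\kappa_0=m\,\frac{2\psi-3}{3\psi-5},\qquad\gamma(g)=k-\kappa_0.
\]

\begin{claim}\label{claim:gamma}
For admissible $g$ we have $\psi\ge4$, $\kappa_0>9/2$ and $g/7-1\le\gamma(g)\le(k-2)/3$. Also, $\gamma(g)/k\to1/3$ as $g\to\infty$.
\end{claim}

\begin{proof}
Here $m\ge7$, so $\varphi(m)\ge4$, and $\psi$ is even because $-1\in H$.
Suppose that $g$ is odd and $\psi=2$. Then $j^4=1$ for all units $j$, so $m\mid240$.
If $-1$ is a square modulo $m$, then $m\mid10$. Otherwise $j^2=1$ for all units, and $m\mid24$.
Thus $m\in\{8,10,12,24\}$, and these are the excluded girths.
The remaining statements follow because $(2\psi-3)/(3\psi-5)$ decreases from $5/7$ to $2/3$ for $\psi\ge4$,
and because $\psi\ge\varphi(m)/2^{s+1}\to\infty$, where $s$ is the number of prime divisors of $m$.
\end{proof}

\begin{theorem}\label{thm:large}
Let $g$ be admissible and let $\delta>0$.
Every graph of minimal degree at least two and girth at least $g$, with $\Lambda$ sufficiently large in terms of $g$ and $\delta$,
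has at least $M+\Lambda^{\gamma(g)-\delta}$ vertices.
\end{theorem}

The theorem follows from a statement about spectra, which we will also apply to the diameter.

\begin{proposition}\label{prop:spectral}
Fix an admissible $g$ and $\kappa>\kappa_0$.
There is no sequence of graphs with $q\to\infty$, maximal degree at most $d=q+1$, average degree $(1-o(1))d$ and girth greater than $k+2$,
in which all but a $o(1)$ fraction of the eigenvalues satisfy $F(\lambda)^2\le q^{k-\kappa}$.
\end{proposition}

We prove two lemmas first.
Lemma~\ref{lem:masses} describes how the spectrum of such a sequence is divided among the zeros of $F$.
Lemma~\ref{lem:dioph} shows that a Galois orbit of bounded size can only be divided in a rather symmetric way.

Let $\theta_i=\pi i/m$ for $1\le i\le k$, and for $x\in\R^k$ let $\hat x(j)=\sum_ix_i\cos2j\theta_i$.
By~\eqref{eq:cheb}, for large $q$ the zeros of $F$ have the form
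\[
r_i=\sqrt q\,f_i(q^{-1/2}),\qquad 1\le i\le k.
\]
For even $g$, the function $f_i$ is the constant $2\cos\theta_i$.
For odd $g$, we have $f_i(u)=2\cos\theta$, where $\theta$ is the solution of $\sin m\theta+u\sin(m-1)\theta=0$ near $\theta_i$.
By the implicit function theorem, $f_i$ is then a convergent power series with real algebraic coefficients, and
\begin{equation}\label{eq:roots}
f_i(u)=2\cos\theta_i-\frac{2\sin^2\theta_i}{m}\,u+O(u^2).
\end{equation}
In both cases the zeros are $\Theta(\sqrt q)$ apart. So a real $\lambda$ with $F(\lambda)^2\le q^{k-\kappa}$ lies in one of the intervals
\[
I_i=\{\lambda:|\lambda-r_i|\le C_g\,q^{(1-\kappa)/2}\},
\]
where $C_g$ depends only on $g$.

\begin{lemma}\label{lem:masses}
For a sequence as in Proposition~\ref{prop:spectral}, suppose that the fraction of eigenvalues in $I_i$ tends to $w_i$ for every $i$.
Then $\hat w(0)=1$, $\hat w(1)=-1/2$, and $\hat w(j)=0$ for $2\le j\le k/2$.
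\end{lemma}

\begin{proof}
Attach infinite trees to the vertices so as to make the graph $d$-regular without creating cycles.
This adds $o(nd)$ edges at the original vertices.
For $2\le2j\le k+2$, the number of closed walks of length $2j$ from any vertex is now the same as in the $d$-regular tree, namely
\[
t_j=\Bigl(\tfrac1{j+1}\tbinom{2j}{j}+o(1)\Bigr)q^j.
\]
A given directed edge occurs at a given step in $t_j/d$ closed walks. Hence the original graph has $\tr A^{2j}=(1-o(1))nt_j$.

So the even moments of $\lambda/\sqrt q$ of order at most $k+2$ converge to those of $2\cos\theta$ under the density $\frac2\pi\sin^2\theta$ on $[0,\pi]$.
By H\"older's inequality, the eigenvalues outside the intervals contribute $o(1)$ to the even moments of order at most $k$.
As $\cos2j\theta$ is an even polynomial of degree $2j$ in $2\cos\theta$, for $2j\le k$ we obtain
$\hat w(j)=\frac2\pi\int_0^\pi\cos2j\theta\,\sin^2\theta\,d\theta$.
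\end{proof}

Say that a complete set of conjugate algebraic integers has \emph{type} $x\in\Z^k$
if it is contained in $\bigcup_iI_i$ and has $x_i$ elements in $I_i$.
The choice of linear forms in the next proof follows the method of Faltings and W\"ustholz~\cite{FW} and of Corvaja and Zannier~\cite{CZ}.

\begin{lemma}\label{lem:dioph}
Let $\kappa>9/2$. If a type $x$ occurs for infinitely many $q$, then $\hat x(j)=\hat x(1)$ for all $j\in H$.
\end{lemma}

\begin{proof}
For a unit $j$, the automorphism of the $m$-th cyclotomic field that raises roots of unity to the power $j$ sends $\hat x(1)$ to $\hat x(j)=\hat x(-j)$.
A subgroup of index at most two contains all squares.
So it suffices to show that $\hat x(1)$ is rational for even $g$, and has degree at most two for odd $g$.

For even $g$, the sum of the squares of the conjugates is an integer equal to
\[
q\,\bigl(2\hat x(0)+2\hat x(1)\bigr)+O(q^{1-\kappa/2}).
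\]
Since $\kappa/2>2$, Roth's theorem shows that $\hat x(1)$ is rational.

For odd $g$, let $t\in\Z$ be the sum of the conjugates, let $u=q^{-1/2}$, and let $f=\sum_ix_if_i=a+bu+\cdots$. Then
\[
t=f(u)/u+O(u^{\kappa-1}),\qquad b=(\hat x(1)-\hat x(0))/m,
\]
the second equality by~\eqref{eq:roots}. We must show that $b$ has degree at most two.
If $a=0$, then $t\to b$ and $b$ is an integer.
Assume that $a\ne0$ and put $s=1/t$, so that $s=u/f(u)+O(u^{\kappa+1})$.
Inverting the power series $u/f(u)$, we find a convergent power series $\eta$ with algebraic coefficients such that
\begin{equation}\label{eq:branch}
v:=qs^2-\eta(s)=O(|s|^\kappa),\qquad\eta(s)=a^{-2}(1-2bs+\cdots).
\end{equation}

We claim that infinitely many of the points $(t,q)$ lie on one algebraic curve.
Consider the space of polynomials with algebraic coefficients spanned by the monomials $t^iq^j$ with $i+2j\le D$.
Its dimension is $r=(1+o(1))D^2/4$ as $D\to\infty$.
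For $P$ in this space, $s^DP(t,q)$ is a polynomial in $s$ and $qs^2=\eta(s)+v$, and so it is a convergent power series in $s$ and $v$.
Give $s^iv^j$ the weight $i+\kappa j$, and list these monomials by increasing weight.
There are $z^2/(2\kappa)+O(z+1)$ of weight at most $z$, so the $l$-th one has weight $z_l=\sqrt{2\kappa l}+O(1)$.

The polynomials whose series omit the first $l-1$ monomials form a subspace of dimension at least $r-l+1$.
Choosing $L_r,L_{r-1},\dots,L_1$ in turn from these subspaces, we get a basis with $|L_l(t,q)|=O(|t|^{D-z_l})$ at our points. Now
\[
\sum_{l=1}^rz_l=(1+o(1))\,\tfrac23\,r\sqrt{2\kappa r}=(1+o(1))\,\frac{\sqrt{2\kappa}}3\,rD .
\]
Since $\kappa>9/2$, we can fix $D$ so that $\prod_l|L_l(t,q)|=O(1/|t|)$.
Regard the $L_l$ as linear forms in the integer vector $(t^iq^j)$, whose norm is $O(|t|^D)$.
By Schmidt's theorem, infinitely many of these vectors lie in one rational hyperplane.
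Hence infinitely many of the points $(t,q)$ lie on a plane curve $Y$ that is irreducible over $\Q$, as claimed.

The curve $Y$ is absolutely irreducible, since it has infinitely many rational points.
By Siegel's theorem it has at most two points at infinity.
So a subsequence of our points converges to a point at infinity that is defined over a field $\mathbb K$ of degree at most two.
The rational function $q/t^2$ takes the value $a^{-2}$ there, so $a^{-2}\in\mathbb K$.
The function $t(q/t^2-a^{-2})$ is then defined over $\mathbb K$, and by~\eqref{eq:branch} it takes the value $-2b/a^2$ there. Therefore $b\in\mathbb K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spectral}]
Suppose that there is such a sequence, and fix $0<\tau<(1/\kappa_0-1/\kappa)/16$.
Call an eigenvalue \emph{heavy} if its multiplicity is at least $\tau n$, and \emph{light} otherwise.
Both classes are closed under conjugation.
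There are at most $1/\tau$ distinct heavy eigenvalues, and for large $q$ they all lie in $\bigcup_iI_i$.

Pass to a subsequence along which the list of types of the heavy Galois orbits is constant, and their multiplicities divided by $n$ converge.
We may also assume that the fractions of the spectrum formed by the heavy and by the light eigenvalues in $I_i$ converge, to $h_i$ and $p_i$ respectively.
The vector $h$ is a linear combination of the types.
So by Lemma~\ref{lem:dioph} there is a number $\xi$ with $\hat h(j)=-\xi$ for all $j\in H$.

Every $j\in H$ is congruent to $\pm j'$ for some $1\le j'\le k/2$. Lemma~\ref{lem:masses}, applied to $w=h+p$, therefore gives
\[
\hat p(\pm1)=\xi-\tfrac12,\qquad\hat p(j)=\xi\quad\text{for the other $\psi-2$ elements $j\in H$.}
\]
Write $p_0=\hat p(0)$. Then $p_0\ge\max(|\xi|,|\xi-\frac12|)\ge\frac14$.
Also $\xi\le\hat h(0)=1-p_0$, that is, $p_0\le2(\frac12-\xi)+\xi$. By the Cauchy--Schwarz inequality,
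\[
p_0^2\le\Bigl(2+\frac1{\psi-2}\Bigr)\sum_{j\in H}\hat p(j)^2 .
\]
The numbers $\hat p(j)$ are the real parts of the Fourier coefficients of $p$, viewed as a function on $\Z/m$ that vanishes at zero.
Parseval's identity thus yields
\begin{equation}\label{eq:uneven}
\sum_{i=1}^kp_i^2\ge\frac1m\Bigl(p_0^2+\sum_{j\in H}\hat p(j)^2\Bigr)\ge\frac{p_0^2}{m}\cdot\frac{3\psi-5}{2\psi-3}=\frac{p_0^2}{\kappa_0}.
\end{equation}

On the other hand, the product over ordered pairs of distinct light eigenvalues
\[
\prod_{\lambda\ne\lambda'}|\lambda-\lambda'|^{\mult(\lambda)\mult(\lambda')}
\]
is a positive integer.
Every difference is at most $2d$.
It is $O(\sqrt q)$ when both eigenvalues lie in $\bigcup_iI_i$, which excludes only $o(n^2)$ pairs counted with multiplicity.
It is $O(q^{(1-\kappa)/2})$ when they lie in the same interval.
Since $\sum_{\lambda\text{ light}}\mult(\lambda)^2\le\tau n^2$, there are at least $(\sum_{i=1}^kp_i^2-\tau-o(1))n^2$ pairs of the last kind.
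Taking the logarithm of the product and dividing by $\frac12n^2\log q$, we obtain in the limit
\[
0\le p_0^2-\kappa\Bigl(\sum_{i=1}^kp_i^2-\tau\Bigr).
\]
With~\eqref{eq:uneven} and $p_0\ge1/4$, this gives $\tau\ge(1/\kappa_0-1/\kappa)/16$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Otherwise there is a sequence of graphs with $\Lambda\to\infty$ and $\Delta<\Lambda^{k-\kappa_0-\delta}$.
Since $\kappa_0>3$, we have $\sigma\to0$.
Let $\kappa=\kappa_0+\delta/2$ and $\beta=q^{k-\kappa}$, so that $\Delta/\beta\to0$.
By Lemmas~\ref{lem:regular} and~\ref{lem:cluster}, the subgraphs $G'$ contradict Proposition~\ref{prop:spectral}.
\end{proof}

\subsection{The Case of Fixed Diameter}

\begin{theorem}\label{thm:diam}
Let $k\ge6$ with $k\notin\{7,9,11,23\}$, and let $\delta>0$.
For all sufficiently large $d$, a graph of maximal degree at most $d$ and diameter at most $k$ has at most
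\[
M(d,2k+1)-d^{\,\gamma(2k+1)/2-\delta}
\]
vertices.
\end{theorem}

\begin{proof}
Let $g=2k+1$ and $q=d-1$. Suppose that $d\to\infty$ along a sequence of graphs whose defect $f$ is less than $d^{\gamma(g)/2-\delta}$.
By Claim~\ref{claim:gamma}, $f<d^{(k-2)/6}$.
Counting the ball around a vertex of degree less than $d$ would give $f\ge q^{k-1}$, so the graphs are $d$-regular.

Suppose that a vertex $v$ lies on a cycle of length at most $k+2$.
The two halves of the cycle are walks from $v$ to a common vertex, with at most $j=\lceil k/2\rceil+1$ edges each.
They have at least $(q-1)q^{k-j-1}$ common non-backtracking continuations with $k-j$ edges.
That many of the $M(d,g)$ non-backtracking walks with at most $k$ edges from $v$ can be dropped without losing an endpoint.
Hence $f\ge q^{(k-3)/2}/2$, which is too large. So the girth is greater than $k+2$.

The matrix $F(A)-J$ is non-negative and has row sums $f$.
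Therefore $|F(\lambda)|\le f$ for the $n-1$ eigenvalues whose eigenvectors are orthogonal to the all-ones vector.
This contradicts Proposition~\ref{prop:spectral} with $\kappa=\kappa_0+\delta$.
\end{proof}

\section{Observations and Open Questions}

\begin{enumerate}
\item
Is $n\ge(1+c)M$ for some absolute $c>0$, for all $d\ge3$ and all large girths?
Our proofs need the eigenvalues to lie in intervals whose length is a negative power of $M$, which an excess of order $M$ does not provide.
\item
Does Theorem~\ref{thm:main} hold for every large $g$?
Divisibility was used to ensure that $\T_R$ permutes the clusters.
For odd $g$ the clusters are not centered at roots of unity, and we know no substitute for this symmetry.
\item
Can the girths $15,19,23,47$ be included in Theorem~\ref{thm:large}?
It would suffice to exclude quadratic irrationals in Lemma~\ref{lem:dioph}.
Girth $10$ presents a different obstacle.
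There $F-1=x^4-3qx^2+q^2-1$ is a product of two integer quadratics whenever $q$ is a Fibonacci number of even index,
so conjugation need not link the inner clusters with the outer ones.
\item
How large must the degree be in Theorems~\ref{thm:large} and~\ref{thm:diam}? The results quoted in Theorem~\ref{thm:tools} give no bound.
\item
What is the true order of the least defect for fixed large diameter $k$?
By Theorem~\ref{thm:diam} and~\cite{CK}, it lies between roughly $d^{k/6}$ and $o(d^k)$.
\end{enumerate}

\end{document}
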